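# Recognizing Kuznetsov components of del Pezzo threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Categorical Torelli theorems recover a Fano threefold from its Kuznetsov component. We study the converse problem of deciding which categories are Kuznetsov components. Let $\mathcal C$ be a noncommutative curve of numerical rank two that contains a line.

(i) *Recognition.* We prove that $\mathcal C$ is the Kuznetsov component of a del Pezzo threefold of degree $3$, $4$ or $5$, unless its lines form a surface with $K^2=16$, $p_g=5$, $q=4$. If the Serre functor satisfies $S^3\cong[5]$, then $\mathcal C$ comes from a smooth cubic threefold.

(ii) *A fake cubic.* We show that the exceptional case occurs. This gives a noncommutative curve that has the Euler lattice of a cubic threefold but does not come from one.

## 1. Introduction

Let $Y_d$ be a complex del Pezzo threefold of Picard rank one and degree $d$, with Kuznetsov component $\mathcal Ku(Y_d)=\langle\mathcal O,\mathcal O(1)\rangle^\perp$. For $2\le d\le4$, Feyzbakhsh, Liu and Zhang [FLZ] recover $Y_d$ from $\mathcal Ku(Y_d)$ by locating a distinguished object, the *gluing object*. Their theorem starts from a category already known to come from a threefold. Here we construct the gluing object, and then the threefold, from intrinsic properties of a category.

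By a *noncommutative curve* we mean an admissible subcategory $\mathcal C\subset\mathrm D^b(X)$, with $X$ smooth projective of any dimension, carrying a Serre-invariant numerical stability condition of global dimension less than two with proper moduli spaces (see Section 2). Its *rank* is that of the numerical Grothendieck group $\mathcal N(\mathcal C)$. A *line* is an object $E$ with
$$\mathrm{RHom}(E,E)=\mathbb C\oplus\mathbb C^2[-1].$$
For $d=3,4,5$, the category $\mathcal Ku(Y_d)$ is a noncommutative curve of rank two, and ideal sheaves of lines are lines [PY].

**Theorem 1.1** (Section 6). *Let $\mathcal C$ be a noncommutative curve of rank two containing a line, with Serre functor $S$. Exactly one of the following holds.*

1. *$\mathcal C\simeq\mathcal Ku(Y_d)$ for a smooth del Pezzo threefold of degree $d\in\{3,4,5\}$.*
2. *$\mathcal C$ is a **fake cubic**: its Euler lattice is that of $\mathcal Ku(Y_3)$, but $S^3\not\cong[5]$, and its lines of a given phase form a smooth projective surface with $K^2=16$, $p_g=5$, $q=4$.*

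*The second case cannot occur if $X$ is a threefold with $b_1(X)=0$.*

**Corollary 1.2.** *A category is the Kuznetsov component of a smooth cubic threefold if and only if it is a noncommutative curve of rank two that contains a line and satisfies $S^3\cong[5]$.*

The invariants in case (2) are those of Schoen's surfaces [Sch]. This case cannot be omitted.

**Theorem 1.3** (Theorem 7.1). *Fake cubics exist.*

Kuznetsov components of Gushel–Mukai threefolds specialize, in smooth proper families, to those of quartic double solids [KS]. Among noncommutative curves of rank two, cubic threefolds have no such new limits.

**Corollary 1.4** (Section 6). *Consider a family of noncommutative curves of rank two over a smooth connected variety, with a relative stability condition. If one fibre is the Kuznetsov component of a smooth cubic threefold, then every fibre is.*

The existence of a line is a hypothesis, and we do not know whether it is automatic when the Euler form is negative definite. We also do not classify the fake cubics.

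The proof has three stages. Riemann–Roch leaves two possibilities for the surface of lines. For one of them, the conormal vectors of a divisor in a four-dimensional moduli space all have the same cone, which is the gluing object. Its Ext-algebra turns out to be an exterior algebra on five generators, and the triple Massey product is the equation of the cubic.

### Related work

- *Classification.* Van Roosmalen [vR] classified numerically finite hereditary categories with Serre duality; this accounts for $d=4,5$. Kikuta, Ouchi and Takahashi [KOT] treated global dimension less than one. Sung [Su] showed that connected categories without exceptional objects and of global dimension less than $6/5$ come from curves. Cubic threefolds have dimension $5/3$, outside these ranges.
- *Moduli spaces.* Our constructions are modelled on the description of the theta divisor of a cubic in [BBF+]. Lemma 2.2 is a form of the lattice-point argument of [LLPZ]. Extracting cohomology from the class of the diagonal goes back to Mukai, Ellingsrud–Strømme and Beauville; see [ES].
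- *Reconstruction.* Natural transformations to rotation and Serre functors are used for Torelli theorems in [HR, LZ]. Recognizing matrix factorizations from an $A_\infty$-structure on an exterior algebra is an idea of Seidel [Se], developed by Efimov and Sheridan.

### Organization of the article

Section 2 normalizes the stability condition, and Section 3 determines the invariants of the surface of lines. Sections 4 and 5 construct the gluing object and compute its Ext-algebra. Section 6 proves Theorem 1.1 and its corollaries. Section 7 constructs a fake cubic.

## 2. Background: noncommutative curves

In Sections 2–6, $\mathcal C$ is as in Theorem 1.1, with stability condition $\sigma=(\mathcal P,Z)$.

### 2.1. Stability conditions

Serre invariance means that $S$ preserves the $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$-orbit of $\sigma$. The global dimension is
$$\sup\{\phi'-\phi:\mathrm{Hom}(\mathcal P(\phi),\mathcal P(\phi'))\ne0\}.$$
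Having proper moduli spaces means being a stability condition over $\mathbb C$ in the sense of [BLM+]. Families of categories are likewise understood as in [BLM+], inside smooth projective families. We use two facts.

**(M)** Semistable objects of fixed class and phase have a proper good moduli space, whose points are the S-equivalence classes [BLM+, Theorem 21.24].

**(P)** A family $\mathcal U$ of semistable objects over a smooth connected projective curve $B$ satisfies
$$\deg\mathcal U:=-2\sqrt3\,\operatorname{Im}\frac{Z(\mathrm R\Gamma(B,\mathcal U))}{Z(\mathcal U_b)}\ \ge\ 0,$$
with equality exactly when its fibres are S-equivalent. This is the Positivity Lemma [BM, Lemma 3.3], [BLM+, Theorem 21.25].

Put $\zeta=e^{i\pi/3}$.

**Proposition 2.1.** *Either $\mathcal C\simeq\mathcal Ku(Y_d)$ with $d=4$ or $5$, or we can change $\sigma$ within its orbit so that the following hold.*

1. *$S$ raises phases by a constant $\tau\in\{\frac43,\frac32,\frac53\}$, and $Z\circ S=e^{i\pi\tau}Z$.*
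2. *$Z$ identifies $\mathcal N(\mathcal C)$ with $\mathbb Z[i]$ if $\tau=\frac32$, and with $\mathbb Z[\zeta]$ otherwise. Moreover*
$$\chi(A,B)=-\operatorname{Re}\big((1+i\kappa)\overline{Z(A)}Z(B)\big),\qquad\kappa=\tan\tfrac{\pi(2-\tau)}2.\tag{2.1}$$
3. *The lines are the stable objects with $|Z|=1$, and there is a line of phase $0$.*

*Proof.* Write $S\mathcal P(\phi)=\mathcal P(f(\phi))$. Since $\mathrm{Hom}(A,SA)\ne0$ for $A\neq0$, the translation number $\tau$ of $f$ lies in $[0,2)$. The action of $S$ on $\mathcal N(\mathcal C)$ has determinant one.

If $Z$ has real rank one, a nonzero slice $\mathcal P(\phi_0)$ is a hereditary heart. Suppose $Z$ has rank two. If $S$ has a real eigenvalue, then $f(\phi_0)=\phi_0+\tau$ for some $\phi_0$, with $\tau\in\{0,1\}$. In this case $\mathcal P((\phi_0,\phi_0+1])$ is hereditary by Serre duality. Otherwise $S$ acts with order $3$, $4$ or $6$, and we may arrange that $f(\phi)=\phi+\tau$. If $\tau<1$, the heart is again hereditary.

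If $\mathcal C$ has a hereditary heart, it is the derived category of that heart. By the main theorem of [vR], each block is the derived category of a tube, a finite acyclic quiver, or a hereditary order on a smooth projective curve. Tubes are excluded because $\mathcal C$ is strongly generated. In rank two, only curves and quivers with two vertices remain. A class with $\chi=-1$ then solves
$$(1-g)r^2=-1\qquad\text{or}\qquad a^2+b^2-Nab=-1,$$
where $g$ is the genus and $N$ the number of arrows. The first equation gives $g=2$. The second gives $N=3$, by Vieta descent. These categories are $\mathcal Ku(Y_4)$ and $\mathcal Ku(Y_5)$; recall that every genus two curve comes from a pencil of quadrics.

In the remaining case (1) holds. Rotation invariance gives $\chi(A,B)=\operatorname{Re}(\gamma\overline{Z(A)}Z(B))$ for some $\gamma\in\mathbb C$, and Serre duality gives $\bar\gamma=e^{i\pi\tau}\gamma$. Scaling $Z$ so that a line has $Z=1$ yields (2.1). Thus $|Z|^2$ is integral on the lattice, so $1$ is a shortest vector. Rotation invariance now proves (2).

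A nonzero semistable object $A$ has $\mathrm{ext}^1(A,A)=\hom(A,A)-\chi(A,A)\ge2$. The weak Mukai lemma [Su, Lemma 2.4] bounds the sum of these numbers over the Harder–Narasimhan factors of $E$ by $\mathrm{ext}^1(E,E)$. Hence lines are semistable, and they are stable because their classes are primitive. The converse follows from (2.1). ∎

From now on we are in the second case of Proposition 2.1. Set
$$\mathbf O=S[-1],\qquad\rho=\mathbf O^{-1}[1].$$
For a cubic threefold, $\mathbf O$ is the rotation functor. When $\tau=\frac53$, these functors raise phases by $\frac23$ and $\frac13$ respectively.

### 2.2. Cones

**Lemma 2.2.** *Let $f\colon A\to B$ be a nonzero map of stable objects with $0<\phi(B)-\phi(A)<1$, and let $U$ be its cone. Let $U'$ be a nonzero proper Harder–Narasimhan truncation of $U$ or, if $U$ is semistable, a nonzero proper subobject of the same phase. Then*
$$Z(U')=\alpha Z(A[1])+\beta Z(B),\qquad0<\beta\le\alpha<1,$$
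*with $\beta<\alpha$ in the first case. In particular, $U$ is stable if the parallelogram spanned by $Z(A[1])$ and $Z(B)$ has no interior lattice point.*

*Proof.* The phases of $U$ lie in $[\phi(B),\phi(A)+1]$. A stable subobject of phase $\phi(A)+1$ would map isomorphically to $A[1]$ and split the triangle. The other endpoint is excluded dually. So $Z(U')$ and $Z(U)-Z(U')$ both lie in the open cone spanned by $Z(A[1])$ and $Z(B)$. Comparing the phases of $U'$ and $U$ gives the inequality between $\alpha$ and $\beta$. ∎

Let $T$ be a product of powers of $S$ and $[1]$ that raises phases by $\frac13$ or $\frac23$. Let $\mathcal V$ be the cone of a map $\mathcal U\otimes L\to T\mathcal U$ over a curve, where $L$ is a line bundle. Riemann–Roch and the identity $\operatorname{Im}(1-e^{i\vartheta})^{-1}=\frac12\cot\frac\vartheta2$ give, in the two cases respectively,
$$\deg\mathcal V=\deg\mathcal U-3\deg L,\qquad\deg\mathcal V=\deg\mathcal U-\deg L.\tag{2.2}$$

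## 3. The surface of lines

Let $F$ be the moduli space of lines of phase $0$. It is smooth and proper of dimension two, hence projective. It has a universal family $\mathcal E$ because $\chi(E,E)=-1$. Write $K=K_F$.

On $F\times F$, a prime denotes pull-back from the second factor, and unprimed classes come from the first. Consider
$$\mathcal H=\mathrm{RHom}(\mathcal E,\mathbf O\mathcal E').$$
Its fibre at $(E,E')$ has cohomology $\mathrm{Ext}^1(E',E)^\vee$ in degree $0$ and $\mathrm{Hom}(E',E)^\vee$ in degree $1$. Near the diagonal $\Delta$ it is therefore a complex $\mathcal O^2\to\mathcal O$. The two entries generate the ideal of $\Delta$, since their derivative is the difference of the Kodaira–Spencer maps. Thus $\mathcal H$ has a line bundle $L$ in degree $0$ and $\mathcal O_\Delta$ in degree $1$:
$$\mathrm{ch}\,\mathcal H=e^{c_1(L)}-\Delta_*\Big(1+\frac K2+\frac{2K^2-c_2(F)}{12}\Big).\tag{3.1}$$

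On a component of $F$, the complex $\mathrm{RHom}(\mathcal E,\mathbf OE')$ has $c_2=1$ if $E'$ lies on that component, and $c_2=0$ otherwise. Its numerical class does not depend on $E'$. Hence $F$ is connected.

Let $P\in H^1(F)\otimes H^1(F)$ be the mixed Künneth component of $c_1(L)$. Let $P^t$ be its pull-back under the exchange of factors, and put $P_\Delta=P|_\Delta$.

**Proposition 3.1.** *We have $\tau=\frac53$, and $(K^2,c_2,q,p_g)$ is $(45,27,5,10)$ or $(16,8,4,5)$. The tensor $P$ is nondegenerate, $P^2=(P^t)^2$, and $\Lambda^2H^1(F,\mathbb Q)\to H^2(F,\mathbb Q)$ is surjective. The Albanese map of $F$ is finite.*

*Proof.* **Step 1.** We show that the $H^2\otimes H^2$ component of $\mathrm{ch}\,\mathcal H$ lies in $\mathrm{NS}_{\mathbb Q}\otimes\mathrm{NS}_{\mathbb Q}$. It is a rational Hodge class, so it suffices to show that its part in $H^0(\Omega_F^2)\otimes H^2(\mathcal O_F)$ vanishes.

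Express $\mathrm{ch}_2$ as half the trace of the square of the Atiyah class. The value of this part on $\xi,\xi'\in T_EF$ is then a multiple of the trace of the product of the corresponding Kodaira–Spencer classes of $\mathcal H|_{\{E\}\times F}$. These classes are the images of $\xi,\xi'\in\mathrm{Ext}^1(E,E)$ under the functor $\mathrm{RHom}(-,\mathbf O\mathcal E)$. Their product vanishes because $\mathrm{Ext}^2(E,E)=0$.

**Step 2.** Let $\Phi(b)=\mathrm R\Gamma(F,\mathcal E\otimes b)$ for $b\in\mathrm D^b(F)$. Define $z=1+z_1+z_2\in H^0\oplus\mathrm{NS}_{\mathbb C}\oplus H^4$ by
$$Z(\Phi b)=\int_F\mathrm{ch}(b)\,z\,\mathrm{td}(F).$$
We have
$$\chi\big(\mathcal H\otimes((b_1^\vee\otimes\omega_F)\boxtimes b_2)\big)=\chi(\Phi b_1,\mathbf O\Phi b_2)=-\chi(\Phi b_2,\Phi b_1).$$
By Step 1 and (2.1), the $H^{\rm ev}\otimes H^{\rm ev}$ part of $\mathrm{ch}\,\mathcal H$ is therefore
$$\operatorname{Re}\big((1-i\kappa)(1-\bar z_1+\bar z_2)(1+z_1'+z_2')\big).\tag{3.2}$$

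Formally twisting $\mathcal E$ by a real divisor class changes neither $P$ nor the diagonal term of (3.1). So we may write
$$z_1=-\frac{ic}{2\kappa},\qquad z_2=(p+ir)[\mathrm{pt}],$$
with $c\in\mathrm{NS}_{\mathbb R}$ and $p,r\in\mathbb R$. By (P), $c$ is positive on every curve. Put
$$n=c^2,\qquad s=\frac{4\kappa^2}{1+\kappa^2},\qquad t=\frac ns.$$
Thus $s=3,2,1$ for $\tau=\frac43,\frac32,\frac53$.

**Step 3.** We compare (3.1) and (3.2) by Künneth bidegree. Degree two gives $c_1(L)=P-\frac12(c+c')$. Bidegrees $(4,0)$ and $(0,4)$ give $p\mp\kappa r=\frac n8-1$, so $r=0$. Bidegree $(2,2)$ gives
$$\Delta_{2,2}=\frac{P^2}2+\frac{cc'}s.\tag{3.3}$$
Hence $c\cdot P^2/2=(1-t)[\mathrm{pt}]\,c'$, and bidegree $(4,2)$ reads
$$-\frac p2\,c=-\frac n{16}\,c-\frac{1-t}2\,c-\frac K2.$$
We also have $c_1(\mathcal H|_\Delta)=K$. Together these give
$$K=(t-2)c,\qquad P_\Delta=(t-1)c.\tag{3.4}$$
Integrating (3.3) over the diagonal gives
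$$b_2(F)=t+\frac{P_\Delta^2}2=t+\frac{st(t-1)^2}2.\tag{3.5}$$
As $P_\Delta$ is a sum of products of integral classes of degree one, $P_\Delta^2$ is even. So $t$ is an integer, and it is positive by (3.5).

By (3.3), $\int cc'P^2/2=n(1-t)$ and $\int(P^2/2)^2=b_2(F)-2t+t^2$. Bidegree $(4,4)$ now reads
$$\Big(\frac n8-1\Big)^2=\frac{n^2}{64}+\frac{n(1-t)}4+\frac{b_2(F)-2t+t^2}6-\frac{2K^2-c_2}{12}.$$
Therefore $c_2=12+2t-2t^2+st(t^2-3t+1)$. Since $c_2=2-4q+b_2(F)$, we obtain
$$4q=2t^2-t-10-\frac{st(t^2-4t+1)}2.$$

**Step 4.** The right side is negative for $t\ge8$. Checking $1\le t\le7$, it is a nonnegative multiple of four in exactly these cases:

| $(s,t)$ | $(1,3)$ | $(1,4)$ | $(1,5)$ | $(1,7)$ | $(3,4)$ |
|---|---|---|---|---|---|
| $q$ | 2 | 4 | 5 | 1 | 3 |
| $b_2(F)$ | 9 | 22 | 45 | 133 | 58 |

By (3.3), $P^2/2$ is symmetric. As a correspondence it acts by $1-t$ on $c$ and by $1$ on $c^\perp$, so it is invertible. Hence $\Lambda^2H^1\to H^2$ is surjective and $\binom{\operatorname{rk}P}2\ge b_2(F)$. This leaves only $(1,4)$ and $(1,5)$, and forces $\operatorname{rk}P=2q$. Noether's formula gives $p_g$.

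Finally, $c$ is ample by Nakai's criterion. The class $(t-1)c=P_\Delta$ comes from the Albanese variety, so the Albanese map contracts no curve. ∎

We keep the notation $c$. Since $\kappa=1/\sqrt3$, we have $\deg(\mathcal E|_B)=3c\cdot B$.

### 3.1. The Abel–Jacobi map

Define
$$a(U)=\det\mathrm{RHom}(\mathcal E,U)\in\mathrm{Pic}(F).$$
This is additive in triangles and algebraic in families. On first homology, $E\mapsto a(\mathbf OE)$ is given by $P$. By Serre duality, $E\mapsto a(E)$ is given by $P^t$. In particular, $a|_F$ is finite.

Define $g\in\mathrm{End}(\mathrm{Pic}^0F)\otimes\mathbb Q$ by $P=(g\otimes1)P^t$. Writing $\equiv$ for equality up to translation, we have $a\circ\mathbf O\equiv g\circ a$ on $F$.

**Lemma 3.2.** *On $F$ we have $a\circ\mathbf O^j\equiv g^j\circ a$ for all $j\in\mathbb Z$.*

*Proof.* Extend an integral multiple $mg$ to an endomorphism of $\mathrm{Pic}(F)$, and put $b=m\,a\circ\mathbf O-mg\circ a$. This is additive and constant on $F$. It suffices to show that constancy on the lines of one phase implies constancy on the lines of the two adjacent phases.

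Suppose $b$ is constant in phase $0$, and fix a line $T$ of phase $\frac23$. On the surface of lines $E_1$ of phase $\frac13$, the complex $\mathrm{RHom}(E_1,T)$ has two terms, rank zero and first Chern class $-c$, by (2.1). So $\mathrm{Hom}(E_1,T)\ne0$ along an ample divisor, or everywhere. By Lemma 2.2, the cone of a nonzero map $E_1\to T$ is a line of phase $1$. Hence $b(E_1)$ is constant along an ample divisor. It is then constant, by the Hodge index theorem.

For phase $-\frac13$, argue in the same way with maps from a fixed line of phase $-\frac23$. ∎

**Proposition 3.3.** *If $K^2=45$, then $g=1$. If $K^2=16$, then $g^3\ne1$, and consequently $S^3\not\cong[5]$.*

*Proof.* If $K^2=45$, then $\Lambda^2H^1\cong H^2$ by dimension. So $P^2=(P^t)^2$ gives $\Lambda^2g=1$, whence $g=\pm1$. Since $P_\Delta\ne0$, the sign is positive.

Suppose $K^2=16$ and $g^3=1$. The kernel of $\Lambda^2H^{1,0}\to H^{2,0}$ is one-dimensional. The $H^{2,0}\otimes H^{0,2}$ part of $P^2=(P^t)^2$ therefore shows that $\Lambda^2g-1$ has rank at most two on $\Lambda^2H^{1,0}$. So the eigenvalues of $g$ on $H^{1,0}$ are $(1,1,1,1)$ or $(\zeta^2,\zeta^2,\zeta^4,\zeta^4)$.

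In the first case $P=P^t$, so both Hodge components of $P$ restrict to $P_\Delta/2$ on the diagonal. Integrating the $H^{2,0}\otimes H^{0,2}$ part of (3.3) over $\Delta$ gives $p_g=P_\Delta^2/8=9/2$, which is absurd.

In the second case, Lemma 3.2 gives $a\circ\rho\equiv-g^{-1}a=(1+g)a$. The two-term complex $\mathrm{RHom}(\mathcal E,\rho\mathcal E)$ on $F$ then has rank zero and
$$c_1=-2c+(P+P^t)|_\Delta=4c.$$
As $-4c$ is not effective, this complex is not generically acyclic. On the other hand, $\hom(E,\rho E)\le1$. Indeed, by (2.2) the cones of a pencil would give a rational curve in $F$, contradicting the finiteness of the Albanese map.

On a general very ample curve $B$, let $L_1$ be the kernel of the complex and $L_2$ the dual of its cokernel. These are line bundles with
$$\deg L_1+\deg L_2\ge4c\cdot B.$$
By Serre duality they give fibrewise nonzero maps $\mathcal E\otimes L_1\to\rho\mathcal E$ and $\rho\mathcal E\otimes L_2\to\mathbf O\mathcal E$. Both have stable cones. By (P) and (2.2), $\deg L_i\le c\cdot B$, a contradiction.

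Finally, $S^3\cong[5]$ means $\mathbf O^3\cong[2]$, which forces $g^3=1$ by Lemma 3.2. ∎

## 4. Construction of the gluing object

In Sections 4 and 5 we assume $K^2=45$. Thus $K=3c$, and $a\circ\rho^j\equiv(-1)^ja$ on $F$.

Let $M$ be the moduli space of stable objects of phase $\frac56$ and class $\zeta^2-1$. It is a smooth proper algebraic space of dimension four. By the local form of $\mathcal H$, the blow-up $\mathrm{Bl}_\Delta(F\times F)$ parametrizes nonzero maps $E\to\mathbf OE'$ up to scalar. By Lemma 2.2, taking cones defines a morphism
$$\pi\colon\mathrm{Bl}_\Delta(F\times F)\longrightarrow M.$$
Let $D$ be the exceptional divisor. Put $\Sigma=\pi(D)$, and let $\Sigma^\circ$ be its smooth locus. For $G=\mathrm{cone}(E\to\mathbf OE')$ we have
$$a(\rho^jG)=(-1)^j\big(a(E')-a(E)\big)+\mathrm{const}.\tag{4.1}$$
In particular, every map $a\circ\rho^j$ is constant on $\Sigma$.

**Proposition 4.1.** *The subspace $\Sigma\subset M$ is a divisor. For $G\in\Sigma^\circ$, let*
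$$y_G\in\mathrm{Ext}^1(G,G)^\vee=\mathrm{Hom}(G,\mathbf OG)$$
*be a nonzero conormal vector. The cone of $y_G$ is stable and independent of $G$.*

We call this cone the *gluing object* $k$. So each $G\in\Sigma^\circ$ gives a triangle
$$G\xrightarrow{y_G}\mathbf OG\xrightarrow{i_G}k\xrightarrow{p_G}G[1].\tag{4.2}$$

*Proof.* **Step 1.** The divisor $D$ is the space of one-dimensional subspaces $\mathcal L\subset\Omega_F$. Put $h=-D|_D=c_1(\Omega_F/\mathcal L)$. Let $\mathcal G$ be the family of cones. For a curve $B\to D$, equation (2.2) gives
$$\deg(\mathcal G|_B)=3c\cdot B-\deg\mathcal L|_B=h\cdot B.\tag{4.3}$$
So $h$ is nef, and it vanishes on curves contracted by $\pi$. It is big because $h^3=K^2-c_2=18$. Hence $\pi|_D$ is generically finite, and $\Sigma$ is a divisor.

By (4.1), $a(E)=a(E')$ on $\pi^{-1}(\Sigma)$. Since $a|_F$ is finite, such pairs form a set of dimension two. Therefore $\pi^*\Sigma=mD$ for some $m\ge1$.

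**Step 2.** We claim the following.

$(*)$ *Let $T$ be a fixed line of phase $\frac23$, respectively $1$. The objects $G\in\Sigma$ with $\mathrm{Hom}(T,G)\neq0$, respectively $\mathrm{Hom}(G,T)\ne0$, lie on a curve.*

Indeed, the cone of such a nonzero map is a line, by Lemma 2.2. So $G$ is the cone of a nonzero map $E\to\mathbf OE'$ in which one of $E,E'$ is fixed. Step 1 forces $E=E'$, and the claim follows.

**Step 3.** Let $k_G$ be the cone of $y_G$. After multiplying $Z$ by a unit,
$$Z(\mathbf OG)=1+\zeta^{-1},\qquad Z(k_G)=3,\qquad Z(G[1])=1+\zeta.\tag{4.4}$$
The interior lattice points of the parallelogram are $1$ and $2$. By Lemma 2.2, the cone of any nonzero map $G\to\mathbf OG$ is semistable.

Let $B\to D$ be a curve meeting $\pi^{-1}(\Sigma^\circ)$. The conormal map $\mathcal O(-\Sigma)|_B\to\Omega_M|_B$ is nonzero. Its saturated image $L$ has degree at least $mh\cdot B\ge h\cdot B$. The cone of $\mathcal G\otimes L\to\mathbf O\mathcal G$ is a semistable family, and by (2.2) and (4.3) its degree is $h\cdot B-\deg L\le0$. By (P), its fibres are S-equivalent. Any two points of $D$ lie on an irreducible curve, so all the $k_G$ are S-equivalent.

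Suppose they are not stable. Then each $k_G$ has a line $T$ as a subobject or quotient of the same phase, with $T$ in a fixed finite set. In the first case $T\to G[1]$ is nonzero, since $\mathrm{Hom}(T,\mathbf OG)=0$. In the second case $\mathbf OG\to T$ is nonzero. For general $G$, both contradict $(*)$. ∎

## 5. The Ext-algebra of the gluing object

Put $k_j=\rho^jk$ and $A_j=\mathrm{Hom}(k,k_j)$. The product $ef=\rho^{|f|}(e)\circ f$ makes $A=\bigoplus_jA_j$ a graded algebra. By comparison of phases, $A_j=0$ unless $0\le j\le5$.

**Proposition 5.1.** *The space $\Theta=A_1$ has dimension five, $A=\Lambda\Theta$, and $k_3\cong k[1]$. The Ext-algebra $\mathsf E$ of $k_0\oplus k_1\oplus k_2$ has components*
$$\mathrm{Hom}(k_i,k_j[d])=\Lambda^{j-i+3d}\Theta,$$
*with composition given by the wedge product.*

The proof uses derivations of $A$ coming from one-forms on $\mathrm{Pic}(F)$.

### 5.1. Natural transformations

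Let $V=H^1(F,\omega_F)$. This is the five-dimensional cotangent space of $\mathrm{Pic}(F)$.

The Serre bimodule of a smooth proper dg category is the linear dual of the diagonal bimodule. Hence bimodule morphisms $\mathrm{id}\to S[-1]$ are linear functionals on the Hochschild homology in cohomological degree one. An element $u\in V$ gives such a morphism on $\mathrm D^b(F)$. Pulling its functional back along $\Psi=\mathrm{RHom}(\mathcal E,-)$ gives a bimodule morphism on $\mathcal C$,
$$x^u\colon\mathrm{id}\to\mathbf O,\qquad\langle x^u_U,\xi\rangle=\pm\int_Fu\cup\mathrm{tr}(\Psi\xi)\quad\text{for }\xi\in\mathrm{Ext}^1(U,U).$$
The trace is the derivative of the determinant. So, on a smooth moduli space of stable objects, $x^u$ is the one-form $\pm a^*u$. Equation (4.1) now gives two facts.

(a) For $G\in\Sigma^\circ$, the map $x^u_{\rho^jG}$ is a multiple of $\rho^j(y_G)$.

(b) If $u\neq0$, then $x^u_{\mathbf OG}\ne0$ for general $G\in\Sigma$.

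For (b), evaluate the pull-back of the one-form on a normal direction to $D$. The result is the value of the nonzero form $a^*u\in H^0(\Omega_F)$ on the corresponding tangent vector of $F$.

**Lemma 5.2.** *We have $x^u_{k_j}=0$ for all $u$ and $j$.*

*Proof.* We treat $j=0$; the other cases are identical. Write $x=x^u$. By naturality and (a),
$$x_k\circ i_G=\mathbf O(i_G)\circ x_{\mathbf OG}=0.$$
Suppose $x_k\ne0$, and put $Q=\mathrm{cone}(x_k)[-1]$. Every $i_G$ lifts to a nonzero map $\mathbf OG\to Q$.

In the normalization (4.4), $Z(Q)=3+3\zeta^{-1}$. If $Q$ were semistable, it would have infinitely many non-isomorphic stable subobjects $\mathbf OG$ of its own phase, which is impossible. By Lemma 2.2, $Q$ therefore has exactly two Harder–Narasimhan factors, of classes $2+\zeta^{-1}$ and $1+2\zeta^{-1}$. The first factor $Q'$ is stable, and every $i_G$ factors through it.

By Lemma 2.2, the cone $T$ of $Q'\to k$ is stable. Its class is $\zeta$, so it is a line. The nonzero map $k\to T$ kills $i_G$, and so it factors through $G[1]$. As $T$ does not depend on $G$, this contradicts $(*)$. ∎

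Represent $x^u$ by a strict map of dg bimodules, so that it is strictly natural on twisted complexes. For $U=k_j$, write $x^u_U=dh_U$. The homotopy $h_U$ is unique up to a boundary, because $\mathrm{Hom}(U,\mathbf OU[-1])=0$. For a morphism $f\colon U\to U'$ between two such objects, define
$$\partial_uf=[\mathbf O(f)h_U-h_{U'}f]\in\mathrm{Hom}(U,\rho^{-1}U').$$
This is bilinear in $u$ and $f$, commutes with shifts up to sign, and satisfies
$$\partial_u(e\circ f)=\partial_u(e)\circ f+\rho^{-1}(e)\circ\partial_u(f).\tag{5.1}$$
On a one-sided twisted complex of shifts of the $k_j$, the homotopies $h_U$ make $x^u$ strictly triangular. The entries next to the diagonal are $\pm\partial_uf$, where $f$ runs over the maps between consecutive terms. In particular, $\partial_uf=0$ implies that $x^u$ vanishes on the cone of $f$.

### 5.2. Proof of Proposition 5.1

**Step 1.** Using $G[1]=\rho\mathbf OG$, put $\theta_G=\rho(i_G)\circ p_G\in A_1$. Since $p_G\circ i_G=0$, we have $\theta_G^2=0$.

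The octahedral axiom gives a triangle $\mathbf OG\to U\to\rho G$ with $U=\mathrm{cone}(\theta_G)[-1]$. If $\partial_u\theta_G=0$, then $x^u_U=0$. By naturality, $x^u_{\mathbf OG}$ then factors through $\mathbf O\rho G[-1]=G$, and so it vanishes by comparison of phases.

By (b), no nonzero $u$ annihilates all the $\theta_G$. We can therefore choose a basis $u_1,\dots,u_5$ of $V$ and elements $\theta_1,\dots,\theta_5$ in the span of the $\theta_G$ such that $(\partial_{u_i}\theta_l)$ is the identity matrix.

**Step 2.** Put $\delta^u_j=\rho^{-j}\partial_u\rho^j\colon A_d\to A_{d-1}$. Then (5.1) becomes
$$\delta^u_j(ef)=\delta^u_{j+|f|}(e)\,f+e\,\delta^u_j(f).$$
Applying this to $\theta_G^2=0$ gives $\delta^u_{j+1}\theta_G=-\delta^u_j\theta_G$. Hence the $\delta^{u_i}_0$ act on words in the $\theta_l$ as the usual odd partial derivatives. In particular, the $32$ increasing monomials $\theta_I$ are linearly independent.

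By (2.1) and Serre duality,
$$9=\chi(k,k_2)=\dim A_2-\hom(k_2,\mathbf Ok).$$
Since $\dim A_2\ge10$, the stable objects $k_2$ and $\mathbf Ok$ are isomorphic. Thus $k_3\cong k[1]$ and $k_5\cong Sk$. It follows that $\dim A_2=\dim A_3=10$, and that the pairings $A_j\times A_{5-j}\to A_5=\mathbb C$ are perfect.

So the $\theta_I$ span $A_2$ and $A_3$. The element $\theta_i\theta_l+\theta_l\theta_i\in A_2$ is killed by all second derivatives, and hence it is zero.

Now let $e\in A_1$. After subtracting a combination of the $\theta_l$, we may assume $e\theta_I=0$ whenever $|I|=4$. Then $e\theta_1$ pairs trivially with $A_3$, so $e\theta_1=0$. Applying $\delta_0^{u_1}$ shows that $e$ is a multiple of $\theta_1$. Thus the $\theta_l$ span $A_1$, and duality gives $A=\Lambda\Theta$.

**Step 3.** The pairing $(u,f)\mapsto\partial_uf$ identifies each $\mathrm{Hom}(k_j,k_{j+1})$ with $V^\vee$. Both $\rho$ and $[1]$ preserve this pairing up to a scalar. Hence, under $k_{j+3}\cong k_j[1]$, the shift acts on these spaces as a multiple of $\rho^3$. The relations $\theta^2=0$ therefore hold at all three vertices of the cycle $k_0\to k_1\to k_2\to k_0[1]$. The arrows generate $\mathsf E$, and counting dimensions gives its description. ∎

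## 6. Reconstruction of the cubic

**Theorem 6.1.** *Suppose $K^2=45$. Let $m_3$ be the triple product of a minimal $A_\infty$-model of $\mathsf E$. Then*
$$W(\theta)=m_3(\theta,\theta,\theta)\in\mathrm{End}(k_0)=\mathbb C$$
*defines a smooth cubic threefold $Y\subset\mathbb P(\Theta)$, and $\mathcal C\simeq\mathcal Ku(Y)$.*

*Proof.* **Step 1.** We show that $W$ determines the $A_\infty$-structure. The algebra $\mathsf E$ is a threefold covering of $\Lambda\Theta$, so it is Koszul. The Koszul resolution computes its Hochschild cohomology by a complex consisting of one copy, for each vertex, of
$$\mathrm{Sym}^l\Theta^\vee\otimes\Lambda^j\Theta,\qquad j\equiv l\pmod3.$$
This term has length $l$ and internal degree $(j-l)/3$.

Internal degree $2-l$ means $j=6-2l$. Hence $\mathrm{HH}^{l,2-l}(\mathsf E)=0$ for $l\ge4$. For $l=3$ there are no coboundaries, and a cochain is a triple of cubic forms. The cocycle condition says that the three forms agree up to fixed signs. So $W$ determines the class of $m_3$.

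If two minimal structures agree below order $l$, their difference in order $l$ is a Hochschild cocycle. When exact, it can be removed by a change of coordinates. Thus $W$ determines the structure up to isomorphism.

Let $\mathrm{MF}(W)$ be the category of graded matrix factorizations of $W$, in which $(3)=[2]$. Let $\bar k$ be the Koszul factorization of the residue field. The objects $\bar k(-j)[j]$, $j=0,1,2$, have Ext-algebra $\mathsf E$ and triple product $\pm W$; see [Dy, §5] and [Sm, Theorem 2]. That computation respects the grading and does not require $W$ to be nonsingular. The sign is absorbed by $\theta\mapsto-\theta$. Hence the $k_j$ and the $\bar k(-j)[j]$ generate equivalent dg categories.

**Step 2.** For each $u$ there is an integer $d$ such that $(x^u)^d\colon U\to\mathbf O^dU$ vanishes for every $U\in\mathcal C$.

Indeed, let $T$ be a strong generator, so that every object is obtained from $T$ using sums, shifts, summands and a bounded number of cones. By comparison of phases, $\mathrm{Hom}(T,\mathbf O^eT)=0$ for large $e$. If the $e$-th and $e'$-th powers of $x^u$ vanish on all $\mathbf O$-translates of two objects, then the $(e+e')$-th power vanishes on all translates of any extension of them. The claim follows.

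**Step 3.** Suppose $W$ is singular at some $\theta\ne0$; this includes the case $W=0$. Choose coordinates $w_1,\dots,w_4,y$ with $w_i(\theta)=0$ and $y(\theta)=1$. Then $W=\sum w_iq_i$ with $q_i\in(w_1,\dots,w_4)$.

Let $U_N$ be the corresponding Koszul factorization of $(w_1,\dots,w_4,y^N)$. The entries of its differential lie in this ideal, and so do the entries of any null-homotopic map. Hence $y^{3j}\colon U_N\to U_N[2j]$ is nonzero for $3j<N$. Thus the total dimension of $\mathrm{Ext}^*(U_N,U_N)$ is unbounded in $N$.

The object $U_N$ is an iterated extension of $\bar k,\bar k(-1),\dots,\bar k(1-N)$, with consecutive extension classes $\pm\theta$. By Step 1 we may regard it as an object of $\mathcal C$. Choose $u$ with $\partial_u\theta\ne0$. On each $\mathbf O^lU_N$, the map $x^u$ is strictly triangular, and its entries next to the diagonal are isomorphisms. These cancel in the cone, which is therefore an extension of just two objects of the form $k_j$.

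By Step 2, $U_N[1]$ is a summand of the cone of $(x^u)^d$. That cone is an iterated extension of $2d$ objects $k_j$. So
$$\dim\mathrm{Ext}^*(U_N,U_N)\le32(2d)^2$$
for all $N$, a contradiction. Hence $Y$ is smooth.

**Step 4.** As $W$ has an isolated singularity, the twists of $\bar k$ split-generate $\mathrm{MF}(W)$ [Dy, BFK]. Orlov's theorem [Or] gives $\mathrm{MF}(W)\simeq\mathcal Ku(Y)$. So the thick subcategory $\mathcal K\subset\mathcal C$ generated by the $k_j$ is equivalent to $\mathcal Ku(Y)$, and in particular it is admissible.

Since $Sk_j\cong k_{j+5}$, we get an orthogonal decomposition $\mathcal C=\mathcal K\oplus\mathcal K^\perp$. The Euler form already has rank two on $\mathcal K$, so objects of $\mathcal K^\perp$ are numerically trivial. Stable objects are indecomposable and numerically nontrivial, so they all lie in $\mathcal K$. They generate $\mathcal C$, and hence $\mathcal C=\mathcal K$. ∎

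*Proof of Theorem 1.1.* The dichotomy follows from Propositions 2.1, 3.1 and 3.3 and Theorem 6.1. The cases are exclusive: $S^3\cong[5]$ for $d=3$, and the Euler form is not definite for $d=4,5$.

Suppose $X$ is a threefold with $b_1(X)=0$. The only component of $\mathrm{ch}(\mathcal E)$ involving $H^1(F)$ is then a class $\gamma\in H^3(X)\otimes H^1(F)$. By Grothendieck–Riemann–Roch, $P^t=\int_X\gamma\gamma'$. This is symmetric because $\gamma$ has even degree. Thus $g=1$, and Proposition 3.3 excludes $K^2=16$. ∎

Corollary 1.2 follows, since $S$ acts on $\mathcal N(\mathcal Ku(Y_d))$ with infinite order for $d=4,5$.

*Proof of Corollary 1.4.* Let $\mathcal F$ be the connected component of the relative moduli space containing the surface of lines of the given fibre. It is proper over the base [BLM+, Theorem 21.24].

The numbers $\chi(S^iE,S^jE)$ are constant on $\mathcal F$. So on every fibre met by $\mathcal F$, the Euler form is negative definite and $S$ has no real eigenvalue. The kernel of $Z$ is $S$-invariant, so it vanishes. The objects of $\mathcal F$ have primitive class and are therefore stable. Thus they are lines.

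Since $\mathrm{Ext}^2(E,E)=0$, the space $\mathcal F$ is also smooth over the base, and hence it surjects onto the base. Every fibre therefore contains a surface of lines with $K^2=45$, and Theorem 6.1 applies. ∎

## 7. A fake cubic

Let $Y$ be the smooth cubic threefold
$$W=x_0^3+x_1^3+x_1y_1^2+x_2^3+x_2y_2^2=0.$$
Let $(b_1,b_2)\in\Gamma=\mu_6\times\mu_6$ fix $x_0$ and act by $x_i\mapsto b_i^{-2}x_i$ and $y_i\mapsto b_iy_i$. Let $H$ be the Heisenberg extension of $\Gamma$ by $\mu_6$. Its commutator pairing $e$ is perfect, and both factors of $\Gamma$ are isotropic.

Let $\mathcal C_0$ be the category of $H$-equivariant objects of $\mathcal Ku(Y)$ on which the centre acts by its tautological character.

**Theorem 7.1.** *The category $\mathcal C_0$ is a fake cubic.*

*Proof.* **Step 1.** The category $\mathcal C_0$ is admissible in $\mathrm D^b([Y/H])$. By [BLS], the latter is admissible in the derived category of a smooth projective variety.

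The Serre-invariant stability condition on $\mathcal Ku(Y)$ is fixed by $\Gamma$. It induces a stability condition with proper moduli spaces on $\mathcal C_0$, for which an object is semistable exactly when its underlying object is [MMS], [PPZ, §4]. The forgetful functor commutes with Serre functors. So $\mathcal C_0$ is a noncommutative curve, with $\tau=\frac53$.

**Step 2.** We claim that
$$\chi_{\mathcal C_0}(A,B)=\tfrac1{36}\chi_Y(A,B).\tag{7.1}$$
By the holomorphic Lefschetz formula, it suffices to show that for $1\ne\gamma\in\Gamma$ the localized Chern character $\mathrm{ch}_{\tilde\gamma}(B)\in H^{\rm ev}(Y^\gamma)$ vanishes, where $\tilde\gamma\in H$ is a lift. The group $\Gamma$ acts on this class by a nontrivial character $e(\gamma,-)^{\pm1}$. We check that this character does not occur in $H^{\rm ev}(Y^\gamma)$.

The fixed locus consists of linear spaces and smooth cubics in eigenspaces of $\gamma$. Nontrivial characters can come only from triples of points and from cubic surfaces. For these the eigenvalue is a cube root of unity, so the eigenspace contains $x_i$ whenever it contains $y_i$. Up to symmetry there are four cases.

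- *Eigenspace $\langle x_i,x_j\rangle$.* Then $\gamma$ has even order, whereas $\Gamma$ acts on the three points through a $3$-group.
- *Eigenspace $\langle x_1,y_1\rangle$.* The only nontrivial character is $b_1^3$. It corresponds to $\gamma=(1,-1)$, whose eigenspace is larger.
- *Eigenspace $\langle x_0,x_1,x_2,y_1\rangle$.* Then $\gamma=(1,-1)$, and $e(\gamma,-)$ is trivial on the second factor of $\Gamma$. The quotient of the surface by that factor is $\mathbb P^2$, on whose cohomology $\Gamma$ acts trivially.
- *Eigenspace $\langle x_1,y_1,x_2,y_2\rangle$.* Then $\gamma$ has order three, so $e(\gamma,-)$ is trivial on $\mu_2\times\mu_2$. In Griffiths' description, the primitive classes fixed by this subgroup are the multiples of the residue of $y_1y_2\,\Omega/W^2$. This class is $\Gamma$-invariant.

This proves (7.1). Hence $\mathcal N(\mathcal C_0)$ embeds in $\mathcal N(\mathcal Ku(Y))$. Induced objects show that the image has finite index, so $\mathcal C_0$ has rank two.

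**Step 3.** Let $\ell\subset Y$ join the $y_1$-coordinate point to a general point of the plane cubic $x_1=y_1=0$. Its stabilizer is $\Gamma_1=\mu_6\times1$, over which $H$ splits. Linearize $\mathcal I_\ell$, and let $E\in\mathcal C_0$ be the induced object.

The underlying object of $E$ is the sum of the ideal sheaves of six distinct lines, which are permuted transitively. So $\mathrm{Hom}(E,E)=\mathbb C$, and $\mathrm{Ext}^j(E,E)=0$ for $j\ne0,1$. By (7.1), $\chi(E,E)=-1$. Thus $E$ is a line.

In equivariant matrix factorizations [BFK], the Serre functor is $(-5)[5]$ twisted by the determinant character of the coordinates. Since $W$ is invariant, $(3)=[2]$ holds equivariantly. On $\Gamma_1$-equivariant objects, $S^3[-5]$ is therefore the twist by $\det^3=b_1^3$, which is a nontrivial character.

So $S^3E[-5]$ is induced from a different linearization of $\mathcal I_\ell$, and it is not isomorphic to $E$. Hence $\mathcal C_0$ is not the Kuznetsov component of a cubic threefold. Its Euler form is definite, which excludes degrees $4$ and $5$. By Theorem 1.1, it is a fake cubic. ∎
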